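\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{geometry}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\hh}{{\mathsf h}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Contractible varieties and rational points]{Contractible varieties, monodromy \\ and rational points}
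\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth variety which is geometrically contractible has a rational point if the ground field is $\bR$ or $\bC((t))$. We show that this fails over $\bC(t)$. More generally, over every function field $K$ which embeds in $\bC$, we construct a smooth affine variety which has no $K$-point, and whose complex points form a contractible manifold for every embedding of $K$. In particular, there are algebraic families of contractible manifolds over a complex curve which have no rational section. Thus the affine analogue of Serre's question on sections of acyclic fibrations has a negative answer, even under the strongest possible hypothesis on the homotopy type of the fibers. The construction uses products of Milnor fibers of plane cusps, whose cohomology is cancelled by monodromy and whose rational points are excluded by a height estimate.
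\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A fiber bundle over a finite complex has a continuous section as soon as its fibers are sufficiently connected. In algebraic geometry, the corresponding problem is to find conditions on a variety over a function field which force it to have a rational point. Graber, Harris and Starr \cite{GHS} proved that rational connectedness is such a condition over the function field of a complex curve. It is natural to look for a condition which, as in topology, depends only on the cohomology or on the homotopy type of the geometric fiber.

In his correspondence with Grothendieck, Serre asked whether a proper family over a curve has a section when its general fiber satisfies $H^i(\mathcal O)=0$ for $i>0$. Graber, Harris, Mazur and Starr \cite{GHMS} gave a negative answer with a family of Enriques surfaces. Lafon \cite{La} then found an explicit Enriques surface without points over $\bC((t))$, and Ottem and Suzuki \cite{OS} found a family of Enriques surfaces with no multisection of odd degree. The fibers in these examples still have a good deal of topology, such as a nontrivial fundamental group. In order to remove all of it one has to give up properness, and consider \emph{contractible} varieties.

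Smooth contractible affine varieties other than affine spaces were discovered by Ramanujam \cite{Ra}. Many more were constructed by tom Dieck--Petrie \cite{DP}, Koras--Russell \cite{KR} and Kaliman--Zaidenberg \cite{KZ}; see \cite{Za} for a survey. Over several fields, contractibility does imply the existence of a rational point. Over $\bR$ this follows from Smith theory, and over $\bC((t))$ from the trace formula of Nicaise \cite{Ni}. Similarly, a smooth variety over a finite field with the \'etale cohomology of a point has a rational point, by the Grothendieck--Lefschetz formula. To our knowledge, no smooth contractible variety without a rational point was known over any field of characteristic zero.

In this paper we construct such varieties over $\bC(t)$, and over every function field which embeds in $\bC$ (Theorem \ref{main}). This includes all finitely generated fields of characteristic zero except the number fields. In geometric terms, every smooth complex curve has a dense open subset carrying a smooth affine family with contractible fibers and no rational section (Corollary \ref{family}).

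The variety is built as a fibration over an affine space $B$. Over certain locally closed subsets of $B$, which contain all rational points, the fibers are products of Milnor fibers $x^\ell-y^p=\gamma$, up to contractible factors. All other fibers are contractible. Each of these subsets contains torus directions, along which the parameters $\gamma$ vary by monomials. If every nontrivial cohomology class of the fiber has monodromy of order divisible by two different primes, then the fibers contribute nothing to the integral cohomology of the total space. This use of coprime exponents goes back to Brieskorn's homology spheres \cite{Br}, and it also underlies the examples of \cite{DP,KR}.

The monomials have to be numerous enough to cancel the cohomology, but sparse enough that no value of the parameters gives a fiber with a rational point. We meet both requirements with a system of congruences indexed by the vertices and edges of a tetrahedron. The absence of points is then deduced from a theorem of Corvaja and Zannier \cite{CZ}. Finally, in order to cover all rational points of $B$ by subsets with torus directions, we use two field extensions of consecutive degrees. This step is analogous to the use of coprime orders by Conner--Floyd \cite{CF} and Oliver \cite{Ol} in their constructions of group actions without fixed points on contractible spaces.

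Our examples have very large dimension, which we have not tried to reduce. The argument does not apply to number fields.

\section{Prerequisites}\label{prereq}

Throughout, $K$ is a field which admits an embedding in $\bC$. Varieties are allowed to be reducible. A topological statement about a $K$-variety, or about the fibers of a $K$-morphism, refers to the complex points obtained from an embedding $K\hookrightarrow\bC$. This embedding is arbitrary, and none of our constructions depends on it.

\subsection{Plane cusps and the surfaces of tom Dieck and Petrie}\label{cusps}
Let $\ell$ and $p$ be distinct primes. The curves
\[ C_u=\{x^\ell-y^p=u\},\qquad u\in\bC^*, \]
are the fibers of the Milnor fibration of a cusp. They are smooth and connected, with $H^0_c(C_u;\bZ)=0$ and $H^2_c(C_u;\bZ)=\bZ$. The group $H^1_c(C_u;\bZ)$ is free. The monodromy acts on it with finite order, and its eigenvalues are
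\begin{equation}\label{eig}
\exp 2\pi i\Big(\frac{\alpha}{\ell}+\frac{\beta}{p}\Big),\qquad \alpha\in\bF_\ell^\times,\ \beta\in\bF_p^\times,
\end{equation}
see \cite[Theorem 9.1]{Mi}.

This family has a smooth extension over $u=0$. Following \cite{DP}, let
\[ Y_{\ell,p}=\Big\{(u,\xi,\eta)\ \Big|\ \frac{(1+u\xi)^\ell-(1+u\eta)^p}{u}=1\Big\}\subset\bA^3, \]
where the fraction is a polynomial. The morphism $u:Y_{\ell,p}\to\bA^1$ is smooth. Over $u\neq0$ it is identified with the family $C_u$ by $x=1+u\xi$, $y=1+u\eta$. Its fiber over $0$ is the line $\ell\xi-p\eta=1$.

\begin{lem}\label{disc}
The preimage in $Y_{\ell,p}$ of a disc $\Delta$ centered at $0$ is simply connected.
\end{lem}

\begin{proof}
The preimage of $\Delta\setminus\{0\}$ is homotopy equivalent to the complement of the irreducible curve $x^\ell=y^p$ in $\bC^2$. Its fundamental group is normally generated by a meridian, and it surjects onto the group in question. A local section of $u$ near $0$ maps to a disc in $\bC^2$ which is transverse to the curve at $(1,1)$. So a meridian bounds a disc in $u^{-1}(\Delta)$.
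\end{proof}

\subsection{Negligible morphisms}\label{negl}
We will use morphisms whose fibers may have cohomology, but which do not change the cohomology of the base.

\begin{df}
Let $Z$ be an affine $K$-variety and $S\subset Z$ a locally closed subvariety. Let $\pi:Y\to Z$ be a smooth affine morphism of relative dimension $r$ with nonempty connected fibers. We call $\pi$ \emph{negligible with center $S$} if:
\begin{enumerate}
\item[(N1)] the fibers over $Z\setminus S$ are contractible;
\item[(N2)] $H^*_c(S;R^i\pi_!\bF_q)=0$ for all $i<2r$ and all primes $q$.
\end{enumerate}
\end{df}

Condition (N2) will be checked by means of the following fact. If $\cL$ is a local system of finite dimensional $\bF_q$-vector spaces on a complex algebraic torus $T$, and $\cL$ has no trivial composition factor, then
\begin{equation}\label{torus}
H^*_c(T;\cL)=0.
\end{equation}
Indeed, over $\overline{\bF}_q$ such a local system is an iterated extension of nontrivial systems of rank one, to which the K\"unneth formula applies.

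The next lemma combines a device of Elkik \cite{El} with an affine modification, as in \cite{KZ}.

\begin{lem}\label{ext}
Let $Z$ be a closed subvariety of an affine space $B$ over $K$, and let $Y\to Z$ be negligible with center $S$. Then there is a morphism $\widetilde Y\to B$, negligible with center $S$, whose restriction to $Z$ is the total space of a vector bundle over $Y$.
\end{lem}

\begin{proof}
Embed $Y$ in an affine space over $Z$, with ideal $J$, and let $Y'=\operatorname{Spec}\operatorname{Sym}(J/J^2)$. This is a vector bundle over $Y$. The module $\Omega_{Y'/Z}$ is free, because it is isomorphic to the pullback of $\Omega_{Y/Z}\oplus J/J^2$. So any embedding $Y'\subset Z\times\bA^a$ has a stably free conormal module $J'/J'^2$, and we make it free by increasing $a$. Lift a basis to elements of $J'$. By Nakayama's lemma, they generate $J'$ after inverting some $g\equiv1$ modulo $J'$. After adding a variable $z$ and the equation $gz=1$, we have presented $Y'$ by equations $F_1=\dots=F_c=0$ whose Jacobian matrix relative to $Z$ has rank $c$ along $Y'$.

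Extend the coefficients of the $F_i$ to polynomials on $B$, and let $f_1,\dots,f_s$ generate the ideal of $Z$. Define $\widetilde Y$ by the equations
\[ F_i=\sum_{j=1}^s y_{ij}f_j,\qquad 1\le i\le c, \]
where the $y_{ij}$ are new variables. The part over $Z$ is $Y'\times\bA^{cs}$. Over a point at which $f_j\ne0$ we can solve for $y_{1j},\dots,y_{cj}$, so the fiber is an affine space. In both cases the relative Jacobian matrix has rank $c$, hence $\widetilde Y\to B$ is smooth. Passing to a vector bundle preserves contractibility of fibers, and shifts the sheaves $R^i\pi_!\bF_q$ by twice the rank. So (N1) and (N2) are preserved.
\end{proof}

\begin{lem}\label{prod}
Let $B$ be an affine space, and let $\pi_a:Y_a\to B$ be finitely many negligible morphisms with pairwise disjoint centers. Then their fiber product $U$ is a smooth affine variety with the integral homology of a point.
\end{lem}

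\begin{proof}
Fix a prime $q$. Let $r_a$ and $S_a$ be the relative dimension and the center of $\pi_a$, and put $\Phi_a=\tau_{<2r_a}R\pi_{a!}\bF_q$. Since the fibers are connected, the trace map gives a distinguished triangle
\[ \Phi_a\longrightarrow R\pi_{a!}\bF_q\longrightarrow\bF_q[-2r_a]\overset{[1]}{\longrightarrow}. \]
By (N1), the stalks of $\Phi_a$ vanish outside the locally closed set $S_a$. Hence $\Phi_a\otimes\Phi_{a'}=0$ for $a\ne a'$, and $H^*_c(B;\Phi_a)=0$ by (N2).

By the K\"unneth formula, the direct image with compact supports of $\bF_q$ under $U\to B$ is $\bigotimes_aR\pi_{a!}\bF_q$. It is therefore an iterated extension of $\bF_q[-2\sum r_a]$ and of shifts of the $\Phi_a$. Thus $H^*_c(U;\bF_q)$ is one-dimensional and concentrated in degree $2\dim U$. By Poincar\'e duality, $U$ has the $\bF_q$-homology of a point. This holds for every $q$, and the integral homology of a variety is finitely generated.
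\end{proof}

For fundamental groups we use Nori's lemma \cite[Lemma 1.5]{No} in the following form. If $U\to B$ is a smooth surjective morphism of smooth connected complex varieties, with connected fibers, then the sequence
\begin{equation}\label{nori}
\pi_1(U_x)\longrightarrow\pi_1(U)\longrightarrow\pi_1(B)\longrightarrow1
\end{equation}
is exact for general $x\in B$. Recall also that a morphism of complex varieties is a topological fiber bundle over a dense Zariski open subset of the target \cite{Ve}.

\subsection{Field extensions and tori}\label{tori}
For a finite extension $L/K$, let $\bA(L)$ be the affine space over $K$ attached to the $K$-vector space $L$. It is the Weil restriction of the affine line over $L$. Let $\bP(L)$ be the projective space of lines in $\bA(L)$. The nonvanishing of the norm $N_{L/K}$ defines open subvarieties
\[ R_L\subset\bA(L),\qquad T_L=R_L/\bG_m\subset\bP(L), \]
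which are tori over $K$. Since $L$ is a field, every $K$-point of $\bP(L)$ lies in $T_L$ and lifts to $R_L(K)=L^\times$. Over $\bC$, the space $\bA(L)$ has one coordinate for each $K$-embedding of $L$, and the norm is the product of these coordinates.

\begin{lem}\label{cut}
Let $L$ and $L'$ be finite extensions of $K$ with $[L':K]=[L:K]+1$, and let $\nu\ge1$. There exist an affine space $B_0$ over $K$ and finitely many disjoint locally closed subvarieties $S\subset B_0$, which together contain $B_0(K)$, such that each $S$ has a $K$-morphism to $T_L^\nu$ or to $T_{L'}^\nu$ which is a trivial fiber bundle over $\bC$.
\end{lem}

\begin{proof}
It suffices to treat $\nu=1$. Indeed, for general $\nu$ we take the $(2\nu-1)$-th power of the resulting space, with the product pieces. At least $\nu$ factors of each piece map to the same torus.

Let $B_0$ be the affine space of endomorphisms of trace $1$ of the $K$-vector space $K\oplus L$. A point of $B_0$ is given by three blocks
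\[ z\in\operatorname{Hom}_K(K,L)=L,\qquad z'\in\operatorname{Hom}_K(L,K)\cong L,\qquad Q\in\operatorname{End}_K(L), \]
where the second identification uses the trace form. Let $W\subset B_0$ be the locus of endomorphisms of rank one. It contains the point $z=z'=Q=0$.

Choose a $K$-linear isomorphism $K\oplus L\cong L'$. Then $R_{L'}$ acts on $W$ by conjugation, and taking the image defines an equivariant morphism $W\to\bP(L')$.

The torus $R_L$ acts on $K\oplus L$ through the second summand, hence on $B_0$ by conjugation, and it preserves $W$. Fix a basis $t_1,\dots,t_d$ of $L$. The complement of $W$ is the disjoint union of the following locally closed sets. Each has an action of $R_L$ and an equivariant morphism to $\bP(L)$.
\begin{enumerate}
\item[(i)] The set $\{z\ne0\}\setminus W$, with conjugation and the map $[z]$.
\item[(ii)] The set $\{z=0,\ z'\ne0\}\setminus W$, with the inverse of conjugation and the map $[z']$.
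\item[(iii)] The set $\{z=z'=0,\ \rk Q=1\}\setminus W$, with conjugation and the map given by the image of $Q$.
\item[(iv)] For $1\le j\le d$, the set on which $z=z'=0$, $\rk Q\ge2$, and $t_j$ is the first basis vector with $Qt_j\ne0$. Here $R_L$ acts by left multiplication on $Q$, and the map is $[Qt_j]$.
\end{enumerate}
In $W$ and in each of these sets, let $S$ be the preimage of $T_{L'}$, respectively $T_L$. These preimages contain all $K$-points. Over $\bC$, the homomorphisms $R_L\to T_L$ and $R_{L'}\to T_{L'}$ split, so equivariance identifies $S$ with the product of the torus and a fiber.
\end{proof}

\subsection{Units on curves}\label{units}
Let $D$ be a smooth connected projective curve of genus $g$ over an algebraically closed field of characteristic zero. Let $\Sigma\subset D$ be finite, and put $\chi=2g-2+|\Sigma|$. A \emph{$\Sigma$-unit} is a nonzero rational function whose zeros and poles lie in $\Sigma$. The degree of a function is its number of poles, counted with multiplicity.

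For a nonconstant function $s$, the Riemann--Hurwitz formula gives the Mason--Stothers inequality $|s^{-1}\{0,1,\infty\}|\ge\deg s+2-2g$. If $s$ is a $\Sigma$-unit, then $s-1$ has at least $\deg s-\chi$ distinct zeros outside $\Sigma$. Their multiplicities add up to at most $\deg s$, so
\begin{equation}\label{mason}
\#\{P\notin\Sigma\mid\ord_P(s-1)=1\}\ \ge\ \deg s-2\chi.
\end{equation}

\begin{thm}[{\cite[Corollary 2.3]{CZ}}]\label{cz}
If $s$ and $s'$ are $\Sigma$-units which are multiplicatively independent modulo constants, then
\[ \sum_{P\notin\Sigma}\min\{\ord_P(s-1),\ord_P(s'-1)\}\ \le\ 3\sqrt[3]{2}\,\big(\chi\cdot\deg s\cdot\deg s'\big)^{1/3}. \]
\end{thm}

\begin{cor}\label{conj}
Let $\sigma$ be an automorphism of $D$ of odd order. If $s$ and $s'=\sigma(s)$ are distinct $\Sigma$-units, then $s-1$ and $s'-1$ have at most $4(\chi(\deg s)^2)^{1/3}$ common zeros outside $\Sigma$.
\end{cor}

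\begin{proof}
The two functions are nonconstant and have the same degree. By Theorem \ref{cz} we may assume that they are multiplicatively dependent modulo constants. Equality of degrees then gives $s'=cs^{\pm1}$ for a constant $c$. A common zero would force $c=1$, hence $\sigma(s)=s^{-1}$. As $\sigma$ has odd order, this gives $s=s^{-1}$, which is impossible for a nonconstant function.
\end{proof}

\section{Main results}\label{results}

From now on $K$ is a \emph{function field}, that is, a finitely generated extension of positive transcendence degree of some field. We continue to assume that $K$ embeds in $\bC$. Write $K=k(C)$, where $C$ is a smooth projective geometrically connected curve over a subfield $k$.

\subsection{Construction}\label{cons}
We first define a system of equations. It depends on an integer $N\ge1$, whose only purpose is to let us find two systems with coprime numerical data.

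\medskip
\noindent\emph{Step 1: the edge primes.}
Label the six edges of a tetrahedron by distinct primes $p\equiv1\pmod{3N}$. The integer
\[ \frac{p^2+p+1}{3}=1+(p-1)\frac{p+2}{3} \]
is congruent to $1$ modulo $p-1$. So it is odd and prime to $N$, and the subgroup $G_p\subset\bF_{p^3}^\times$ of this order embeds with index $3$ in $\bF_{p^3}^\times/\bF_p^\times$. Put $G=\prod_pG_p$, and write $\sigma_p$ for the components of $\sigma\in G$.

A \emph{flag} is a pair consisting of a vertex and an edge through it. Let $\cB$ be the set of the twelve flags, and put
\[ E=\cB\times G,\qquad n=|E|. \]
For the two flags $b,b'$ on an edge $p$, choose $v_b,v_{b'}\in\bF_{p^3}^\times$ in different cosets of $G_p\bF_p^\times$. For $e=(b,\sigma)$ put $v_e=\sigma_pv_b$. Then
\begin{equation}\label{indep}
v_{(b,\sigma)}\ \text{and}\ v_{(b',\sigma')}\ \text{are linearly independent over $\bF_p$, for all $\sigma,\sigma'\in G$.}
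\end{equation}

\medskip
\noindent\emph{Step 2: the Galois cover.}
Choose a Galois extension $F/K$ with group $G$ which is regular over $k$. It exists because $G$ is abelian: take a regular $G$-cover of $\bP^1_\bQ$, see \cite[\S4.2]{Se}, and pull it back along a finite morphism $C\to\bP^1_k$ with disjoint branch locus. Let $D$ be the smooth projective curve over $\bar k$ attached to $F$, and let $g$ be its genus.

Choose $\theta\in F^\times$ and $P_0\in D$ such that
\[ \ord_{P_0}\theta=1,\qquad\ord_{P_0}\sigma(\theta)=0\quad\text{for }\sigma\ne1. \]
For example, one can subtract a general element of $k$ from a primitive element of $F/K$. Let $\Sigma_0$ be the set of zeros and poles of the conjugates of $\theta$.

\medskip
\noindent\emph{Step 3: the vertex primes.}
Choose $\epsilon>0$, and then an integer $\Lambda\ge2$, such that
\begin{equation}\label{consts}
2\epsilon+4n^2\epsilon^{1/3}<1,\qquad 2g+|\Sigma_0|+4n\le\epsilon\Lambda.
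\end{equation}
Label the four vertices by distinct primes $\ell>3\Lambda^5$ which do not divide $N$ and differ from the edge primes. We identify vertices and edges with their labels, so that a flag is a pair $b=(\ell,p)$. Let $m$ be the product of the ten labels. By construction, $m|G|$ is prime to $N$.

At each vertex, number the three flags as $b_0,b_1,b_2$. For every flag $b=(\ell,p)$, choose an integer $a_b$ with
\[ a_b\equiv1\pmod p,\qquad a_b\equiv i\Lambda^{i+3}\pmod\ell\quad\text{if }b=b_i. \]

\medskip
\noindent\emph{Step 4: the equations.}
For a label $r$, let $E_r\subset E$ consist of the pairs $(b,\sigma)$ for which $r$ belongs to the flag $b$. Let $M\subset\bZ^E$ be the group of vectors $w$ satisfying
\begin{align}
\sum_{e\in E_p}w(e)\,v_e&=0\quad\text{in }\bF_{p^3},&&\text{for every edge }p,\label{Mp}\\
w(b_i,\sigma)&\equiv\Lambda^i\,w(b_0,\sigma)\pmod\ell,&&\text{for every vertex $\ell$ and all $i,\sigma$}.\label{Ml}
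\end{align}
It is stable under the action $(\kappa w)(b,\sigma)=w(b,\kappa^{-1}\sigma)$ of $G$.

Choose generators $w_1,\dots,w_\nu$ of $M$, with all entries positive, such that
\begin{equation}\label{one}
\text{for each $e\in E$ there is a $j$ with $w_j(e)=1$.}
\end{equation}
To see that this is possible, let $e=((\ell,p),\sigma)$. The constant vector $1$ satisfies (\ref{Mp}), and $\Lambda$ is invertible modulo $\ell$. So the Chinese remainder theorem gives $w\in M$ with $w(e)\equiv1$ modulo $\ell p$. Moreover, we stay in $M$ if we change any entry of a vector by a multiple of the product of the two labels of its flag.

For $\tau=(\tau_1,\dots,\tau_\nu)\in F^\nu$, put
\[ \gamma_b(\tau)=\theta^{a_b}\prod_{j=1}^\nu\prod_{\sigma\in G}\sigma^{-1}(\tau_j)^{w_j(b,\sigma)}. \]
This defines a $K$-morphism $\gamma_b:\bA(F)^\nu\to\bA(F)$. For $e=(b,\sigma)$, its conjugate $\gamma_e=\sigma(\gamma_b)$ is
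\begin{equation}\label{gamma}
\gamma_e=\sigma(\theta)^{a_b}\prod_{j=1}^\nu\prod_{\kappa\in G}\kappa(\tau_j)^{(\kappa w_j)(e)}.
\end{equation}
Let $\cV\subset R_F^\nu\times\bA(F)^{24}$ be the $K$-variety defined by the twelve equations
\begin{equation}\label{eqs}
x_b^{\ell}-y_b^{p}=\gamma_b(\tau),\qquad b=(\ell,p)\in\cB.
\end{equation}
The projection $\pi:\cV\to R_F^\nu$ is smooth and affine. Over $\bC$, it is the pullback under $(\gamma_e)_{e\in E}$ of a product of $n$ Milnor fibrations. It has the following two properties, which are proved in Sections \ref{mon} and \ref{pts}.

\begin{prop}\label{A}
For every prime $q$ and every $i<2n$, the local system $R^i\pi_!\bF_q$ has no trivial composition factor.
\end{prop}

\begin{prop}\label{B}
The variety $\cV$ has no $K$-point.
\end{prop}

\noindent\emph{Step 5: descent to the tori $T_L^\nu$.}
Let $L/F$ be a finite extension of degree divisible by $m$. Pull $\cV$ back to $R_L^\nu$ by setting $\tau_j=N_{L/F}(z_j)$. Multiplying $z_j$ by a scalar $t$ multiplies $\gamma_b$ by a power $t^c$ with $m\mid c$. So the action of $\bG_m^\nu$ lifts, by $x_b\mapsto t^{c/\ell}x_b$ and $y_b\mapsto t^{c/p}y_b$. The pullback therefore descends to a smooth affine morphism
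\[ \cV_L\longrightarrow T_L^\nu. \]
Since $K$-points of $T_L$ lift to $R_L$, we have $\cV_L(K)=\emptyset$. The maps from $R_L$ to $R_F$ and to $T_L$ are surjective on fundamental groups, so Proposition \ref{A} holds for $\cV_L$ as well.

We carry out Steps 1--4 twice, first with $N=1$ and then with $N=m|G|$. The objects obtained the second time are denoted by $G',F',m',\cV'$. By repeating generators, we may assume that $\nu$ is the same for both. As $m|G|$ and $m'|G'|$ are coprime, there is an integer $d>0$ such that $m|G|$ divides $d$ and $m'|G'|$ divides $d+1$. By adjoining roots of functions with a simple zero, we find fields
\[ L\supset F,\quad[L:K]=d,\qquad L'\supset F',\quad[L':K]=d+1. \]
We now have the two families $\cV_L\to T_L^\nu$ and $\cV'_{L'}\to T_{L'}^\nu$.

\medskip
\noindent\emph{Step 6: the base and the centers.}
Apply Lemma \ref{cut} to $L$, $L'$ and $\nu$. Write each of the resulting pieces as
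\[ S=\overline S\setminus\{f_1=\dots=f_c=0\}, \]
where the $f_i$ are polynomials on $B_0$. For each $S$, introduce its own set of variables $y_{ji}\in\bA(L)$, for $1\le j\le\nu$ and $1\le i\le c$. Let $B$ be the affine space obtained by adjoining all these variables to $B_0$, and let $\pr:B\to B_0$ be the projection.

Fix $S$. Define morphisms $\lambda_j:B\to\bA(L)$ and polynomials $\delta_j$ on $B$ recursively by
\[ \delta_0=1,\qquad\lambda_j=\delta_{j-1}\sum_{i=1}^cf_i\,y_{ji}-1,\qquad\delta_j=\delta_{j-1}\,N_{L/K}(\lambda_j). \]
We attach to $S$ families of two types.

\emph{Type I.} For $1\le j\le\nu$, let $Z_j$ be the closed subvariety $\pr^{-1}(\overline S)\cap\{\lambda_j=0\}$ of $B$. The $f_i$ have no common zero on $Z_j$, so $Z_j$ maps to $S$, and hence to $T_L^\nu$ or to $T_{L'}^\nu$. We take the pullback of $\cV_L$, respectively $\cV'_{L'}$, to $Z_j$. Its center is all of $Z_j$.

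\emph{Type II.} Partition $S$ into finitely many sets $S'=Z'\setminus\{f=0\}$, where $Z'\subset B_0$ is closed and $f$ is a polynomial. For each of them, consider the morphisms
\[ u_b=f^m\,\gamma_b\big(N_{L/F}(\lambda_1),\dots,N_{L/F}(\lambda_\nu)\big):\ \pr^{-1}(Z')\longrightarrow\bA(F). \]
For $b=(\ell,p)$, the Weil restriction from $F$ to $K$ of $Y_{\ell,p}\to\bA^1$ is a smooth affine morphism to $\bA(F)$. We pull it back by $u_b$, and take the fiber product of these pullbacks over all flags. This is a family over the closed subvariety $\pr^{-1}(Z')$. Its center is $\pr^{-1}(S')\cap\{\delta_\nu\ne0\}$.

\begin{lem}\label{centers}
The families of types I and II are negligible with the stated centers. The centers are pairwise disjoint, and their union contains $B(K)$. None of the families has a $K$-point lying over its center.
\end{lem}

\begin{proof}
The centers attached to $S$ lie in $\pr^{-1}(S)$. On $Z_j$ we have $\delta_{j-1}\ne0$ and $\delta_j=\dots=\delta_\nu=0$. This proves that the centers are disjoint. At a $K$-point of $\pr^{-1}(S)$, either some $\lambda_j$ vanishes, or all $\lambda_j$ lie in $L^\times$ and $\delta_\nu\ne0$. So the centers contain $B(K)$.

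Consider a family of type I. It has no $K$-point by Step 5, and (N1) is vacuous. The morphism
\[ (\pr,\lambda_1,\dots,\lambda_{j-1}):Z_j\longrightarrow S\times R_L^{j-1} \]
is a locally trivial bundle of affine spaces, because where $f_i\ne0$ we can solve successively for $y_{1i},\dots,y_{ji}$. The local systems in (N2) come from a torus which is a direct factor of $S$ over $\bC$. Hence (N2) follows from Step 5, from (\ref{torus}), and from the K\"unneth formula.

Now consider a family of type II. Over $\bC$, it is the fiber product of the pullbacks of $n$ surfaces $Y_{\ell,p}$ under the coordinates $u_e$, $e\in E$, of the morphisms $u_b$. All exponents $(\kappa w_j)(e)$ in (\ref{gamma}) are positive. So each $u_e$ vanishes exactly where $f\delta_\nu=0$, and the fibers outside the center are affine spaces. This proves (N1).

Over the center we absorb the factor $f^m$ by rescaling $x_b$ and $y_b$. The family then becomes the pullback of $\cV$ under $(N_{L/F}(\lambda_j))_j$. By Proposition \ref{B}, it has no $K$-point there. Finally, $(\lambda_1,\dots,\lambda_\nu)$ identifies each fiber of the center over $S'$ with the product of $R_L^\nu$ and an affine space. By Proposition \ref{A} and (\ref{torus}), the local systems in (N2) have no compactly supported cohomology on any of these fibers. The Leray spectral sequence gives (N2).
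\end{proof}

\begin{df}\label{defU}
Extend to $B$, by Lemma \ref{ext}, each family of type I or II which is not already defined over all of $B$. We define $U$ to be the fiber product over $B$ of all the resulting families.
\end{df}

\subsection{Main theorem}\label{mt}
We can now state our result.

\begin{thm}\label{main}
Let $K$ be a function field which embeds in $\bC$, for example $K=\bC(t)$ or $K=\bQ(t)$. Then the variety $U$ of Definition \ref{defU} is smooth and affine over $K$, and it has the following properties.

\smallskip
\noindent(a) For every embedding $K\hookrightarrow\bC$, the manifold $U(\bC)$ is contractible.

\smallskip
\noindent(b) The set $U(K)$ is empty.
\end{thm}

\begin{rem}
(i) A smooth contractible complex affine variety of dimension at least three is diffeomorphic to a Euclidean space, see \cite{Za}. So the existence of a rational point is not guaranteed even when the complex points are diffeomorphic to an affine space.

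\noindent(ii) If $K$ is the function field of a complex curve, then $U$ has a point over the completion of $K$ at every point of the curve, by \cite{Ni}. Thus $U$ violates the Hasse principle.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{prod} and \ref{centers}, the variety $U$ is smooth and affine, and it has the integral homology of a point.

(a) By the theorems of Hurewicz and Whitehead, it remains to show that $U$ is simply connected.

Since $B_0(K)$ is Zariski dense, one of the sets $S'$ of Step 6 is dense in $B_0$. The corresponding family of type II is defined over all of $B$, and every other center is nowhere dense. We use the notation $f,\lambda_j,u_e$ for this family. Over $\bC$, the morphism $U\to B$ is thus a fiber product of the $n$ families of curves $u_e^*Y_{\ell,p}$ and of further smooth surjective morphisms with contractible general fibers.

Let $B^\circ\subset B$ be a dense Zariski open set over which all these factors are fiber bundles. By (\ref{nori}), the group $\pi_1(U)$ is generated by the images of the fundamental groups of the $n$ curves over a point of $B^\circ$. As $B^\circ$ is connected, it suffices to show for each $e\in E$ that the $e$-th curve has trivial image over some point of $B^\circ$.

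By (\ref{one}), there is a $j$ with $w_j(e)=1$. By (\ref{gamma}), the function $u_e$ is a constant times a monomial in $f$ and in the complex coordinates of $\lambda_1,\dots,\lambda_\nu$. In this monomial, some coordinate $z$ of $\lambda_j$ has exponent $1$. Over a point of $S'$, we can prescribe $\lambda_1,\dots,\lambda_{j-1}\in R_L$ and $\lambda_j\in\bA(L)$ freely. Choose them so that $z$ is the only vanishing coordinate of $\lambda_j$. At the resulting point $x\in B$ we have $dz\ne0$. We also have $\delta_j=0$, so that $\lambda_{j+1}=\dots=\lambda_\nu=-1$. Hence $u_e$ is a unit times $z$ near $x$.

Take a small holomorphic disc $\Delta\subset B$ through $x$ which is transverse to $z=0$ and not contained in $B\setminus B^\circ$. We may assume that $u_e$ identifies $\Delta$ with a disc centered at $0$. After shrinking it, we may also assume that every other factor of $U\to B$ has a section over $\Delta$, because these factors are smooth and surjective. The sections define a map
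\[ Y_{\ell,p}|_\Delta\longrightarrow U. \]
Over a point of $\Delta\cap B^\circ$, it is the inclusion of the $e$-th curve as a factor of the fiber. Its source is simply connected by Lemma \ref{disc}, which proves (a).

(b) A $K$-point of $U$ would lie over a point of $B(K)$, and hence over one of the centers. By Lemma \ref{ext}, it would map to a $K$-point of the corresponding family of type I or II. This contradicts Lemma \ref{centers}.
\end{proof}

\begin{cor}\label{family}
Let $C$ be a smooth connected complex curve. There exist a dense Zariski open subset $C^\circ\subset C$ and a smooth affine morphism $\cU\to C^\circ$ which is a topological fiber bundle with contractible fibers, and which has no rational section.
\end{cor}

\begin{proof}
Apply the theorem to $K=\bC(C)$, and spread $U$ out to a smooth affine morphism $\cU\to C^\circ$. After shrinking $C^\circ$, it is a fiber bundle. It is defined over a countable algebraically closed field $k_0\subset\bC$. A very general point $x\in C^\circ$ gives an embedding $k_0(C)\hookrightarrow\bC$. This extends to an embedding of $K$, since both $K$ and $\bC$ have the transcendence degree of the continuum over $k_0(C)$. The fiber over $x$ is the corresponding base change of $U$, so it is contractible. A rational section would be a $K$-point of $U$.
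\end{proof}

\subsection{On the monodromy}\label{mon}
In this section we prove Proposition \ref{A}. We begin with a property of the groups $G_p$, which comes from Singer's description of finite projective planes \cite{Si}.

\begin{lem}\label{singer}
Let $\varphi:\bF_{p^3}\to\bF_p$ be a nonzero linear form, and let $v\in\bF_{p^3}^\times$. Then $\varphi$ takes both zero and nonzero values on $G_pv$.
\end{lem}

\begin{proof}
The group $\Pi=\bF_{p^3}^\times/\bF_p^\times$ is a projective plane, and $\ker\varphi$ defines a line $X\subset\Pi$ with $p+1$ points. The order of the stabilizer of $X$ in $\Pi$ divides both $p+1$ and $p^2+p+1$. So every nontrivial translate of $X$ is a different line, and meets $X$ in exactly one point. For a nontrivial character $\psi$ of $\Pi$, it follows that
\[ \Big|\sum_{x\in X}\psi(x)\Big|^2=p+1+\sum_{y\ne1}\psi(y)=p. \]
Apply this to the two characters of order three. We find that $X$ meets every coset of $G_p$ in at least $(p+1-2\sqrt p)/3>0$ points. On the other hand, $X$ contains no coset, since $|G_p|>p+1$ for $p\ge7$.
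\end{proof}

\begin{lem}\label{two}
Let $I\subset E$ be nonempty. For each of the ten labels $r$, let $\alpha_r\in\bF_r^{E_r}$ be a vector whose support is exactly $I\cap E_r$. Then, for at least two labels $r$, the homomorphism
\[ M\longrightarrow\bF_r,\qquad w\longmapsto\langle\alpha_r,w\rangle=\sum_{e\in E_r}\alpha_r(e)\,w(e), \]
is nonzero.
\end{lem}

\begin{proof}
Call a label \emph{null} if its homomorphism is zero, and put $I_b=\{\sigma\in G\mid(b,\sigma)\in I\}$. By the Chinese remainder theorem, $M$ maps onto the subspace of $\bF_r^{E_r}$ defined by the equations (\ref{Mp}) or (\ref{Ml}) for $r$. So if $r$ is null, then $\alpha_r$ annihilates this subspace. This has three consequences.

\smallskip
(1) Let $p$ be a null edge. Then $\alpha_p(e)=\varphi(v_e)$ for a linear form $\varphi$. If $\varphi=0$, then $I_b=\emptyset$ for both flags $b$ on $p$. Otherwise Lemma \ref{singer} shows that, for both flags, $I_b$ is the preimage in $G$ of a nonempty proper subset of $G_p$.

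(2) Let $\ell$ be a null vertex. Then $\sum_i\Lambda^i\alpha_\ell(b_i,\sigma)=0$ for every $\sigma$. So no $\sigma$ belongs to exactly one of the sets $I_{b_0},I_{b_1},I_{b_2}$.

(3) Suppose that a vertex and the three edges through it are all null. By (1), the sets $I_{b_0},I_{b_1},I_{b_2}$ are preimages of proper subsets of three different factors of $G$. If one of them were nonempty, some $\sigma$ would lie in it and in neither of the others, contrary to (2). So all three are empty. By (1) again, $I\cap E_p=\emptyset$ for each of the three edges.

\smallskip
Assume now that all labels are null, with the possible exception of one label $r$. If $r$ is a vertex, then (3) applies at the other three vertices. Every edge contains one of them, so $I=\emptyset$. If $r$ is an edge, then (3) applies at the two vertices not on $r$. The other five edges each contain one of them, so $I\subset E_r$. Then (2), applied at the two ends of $r$, shows that $I=\emptyset$. In both cases we have a contradiction.
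\end{proof}

\begin{proof}[Proof of Proposition \ref{A}]
Over $\bC$, the functions $\kappa(\tau_j)$ are coordinates on the torus $R_F^\nu$. By (\ref{gamma}), the map $(\gamma_e):R_F^\nu\to(\bC^*)^E$ sends the fundamental group onto the subgroup of $\bZ^E$ generated by the vectors $\kappa w_j$, which is $M$.

By the K\"unneth formula and Section \ref{cusps}, the stalks of $R^i\pi_!\bZ$ are free, and $M$ acts on them through a finite quotient. For $i<2n$, each K\"unneth summand has a factor $H^1_c$ at a nonempty set $I\subset E$ of positions, and a factor $H^2_c$ at the others. By (\ref{eig}), the complex characters which occur in this summand have the form
\[ w\longmapsto\prod_r\exp\big(2\pi i\,\langle\alpha_r,w\rangle/r\big), \]
with vectors $\alpha_r$ as in Lemma \ref{two}. By that lemma, the order of each such character is divisible by two different primes. Its reduction modulo any prime $q$ is therefore nontrivial. These reductions are the composition factors of $R^i\pi_!\overline{\bF}_q$.
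\end{proof}

\subsection{On rational points}\label{pts}
In this section we prove Proposition \ref{B}. Suppose that the equations (\ref{eqs}) have a solution with $x_b,y_b\in F$ and $\tau_j\in F^\times$. For $b=(\ell,p)$ and $e=(b,\sigma)$, define $s_b$ and $s_e$ by
\[ s_b=\frac{x_b^\ell}{\gamma_b},\qquad s_b-1=\frac{y_b^p}{\gamma_b},\qquad s_e=\sigma(s_b). \]
We regard them as functions on $D$. For every point $P\in D$, formula (\ref{gamma}) shows that the vector with entries
\[ \ord_P\gamma_e-a_b\ord_P\sigma(\theta),\qquad e=(b,\sigma)\in E, \]
belongs to $M$. This gives a relation at each vertex and at each edge.

\begin{lem}\label{vertex}
Let $b,b'$ be distinct flags at a vertex, with $s_b\ne0$ and $s_{b'}\ne0$.

\noindent(a) One of $s_b,s_{b'}$ has degree at least $\Lambda$.

\noindent(b) If both have degree at most $\hh$, then each conjugate of $s_b$ has at most $4\hh/\Lambda$ distinct zeros and poles outside $\Sigma_0$.
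\end{lem}

\begin{proof}
Let $\ell$ be the vertex, and let the two flags be $b_i$ and $b_j$, with $i<j$. Fix $\sigma$ and $P$, and let $o_i,o_j$ be the orders at $P$ of $\sigma(s_{b_i})$ and $\sigma(s_{b_j})$. For both flags we have $\ord_Ps_e\equiv-\ord_P\gamma_e$ modulo $\ell$. So (\ref{Ml}) and the choice of the $a_b$ give
\[ o_j-\Lambda^{j-i}o_i+(j-i)\Lambda^{j+3}\ord_P\sigma(\theta)\equiv0\pmod\ell. \]
Suppose that $|o_i|<\Lambda$ and $|o_j|<\Lambda$. If $P=P_0$ and $\sigma=1$, then the left side lies strictly between $0$ and $3\Lambda^5<\ell$, which is impossible. This proves (a). If $P\notin\Sigma_0$, then the congruence forces $o_j=\Lambda^{j-i}o_i$, and hence $o_i=o_j=0$.

So at each point outside $\Sigma_0$ where one of the two functions has a zero or a pole, one of them has a zero or a pole of order at least $\Lambda$. A function of degree at most $\hh$ has at most $2\hh/\Lambda$ zeros and poles of that order, and (b) follows.
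\end{proof}

For a flag $b=(\ell,p)$ with $s_b\ne1$, and for $P\in D$, put
\[ \partial_b(P)=\sum_{\sigma\in G}\ord_P\big(\sigma(s_b)-1\big)\,v_{(b,\sigma)}\ \in\ \bF_{p^3}. \]

\begin{lem}\label{edge}
Let $b,b'$ be the two flags on an edge, with $s_b\ne1$ and $s_{b'}\ne1$. Then $\partial_b+\partial_{b'}$ vanishes outside $\Sigma_0$, and it does not vanish at $P_0$.
\end{lem}

\begin{proof}
Let $p$ be the edge. We have $\ord_P(s_e-1)\equiv-\ord_P\gamma_e$ modulo $p$ for $e\in E_p$, and $a_b\equiv a_{b'}\equiv1$. So (\ref{Mp}) gives
\[ \partial_b(P)+\partial_{b'}(P)=-\sum_{\sigma\in G}\ord_P\sigma(\theta)\cdot\sigma_p(v_b+v_{b'}). \]
This is zero for $P\notin\Sigma_0$. At $P_0$ it equals $-(v_b+v_{b'})$, which is nonzero by (\ref{indep}).
\end{proof}

Call a flag $b$ \emph{trivial at its vertex} if $s_b=1$. Call it \emph{trivial at its edge} if $s_b\ne1$ and $\partial_b$ vanishes identically; this holds for example when $s_b=0$. By Lemmas \ref{vertex}(a) and \ref{edge},
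\begin{equation}\label{notwo}
\text{two different flags are never trivial at the same label.}
\end{equation}
Since there are twelve flags and only ten labels, this produces a set of flags on which both kinds of relations can be used.

\begin{lem}\label{core}
There is a nonempty set $A\subset\cB$ with the following properties.
\begin{enumerate}
\item[(i)] For $b\in A$, we have $s_b\ne0,1$, and $\partial_b$ does not vanish identically.
\item[(ii)] For $b\in A$ and each of its two labels $r$, there is another flag containing $r$ which either belongs to $A$ or is trivial at $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider rules which assign each flag to one or to both of its labels, subject to two conditions:
\begin{itemize}
\item a flag $b$ assigned to both of its labels has $s_b\ne0,1$;
\item a flag assigned only to $r$ is either trivial at $r$, or is the only flag assigned to $r$.
\end{itemize}
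Such a rule exists: assign $b$ to its vertex if $s_b=1$, to its edge if $s_b=0$, and to both otherwise. Choose a rule for which the set $A$ of flags assigned to both labels is as small as possible.

Let $b\in A$, and let $r$ be one of its labels. If $b$ were trivial at $r$, or were the only flag assigned to $r$, then we could withdraw $b$ from its other label. Both conditions would still hold, contrary to minimality. This proves (i), and it shows that a second flag is assigned to $r$. By the second condition, that flag belongs to $A$ or is trivial at $r$. This proves (ii).

Finally, some label has at least two flags assigned to it, because $12>10$. If $A$ were empty, both would be trivial at that label, contrary to (\ref{notwo}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{B}]
Let $A$ be as in Lemma \ref{core}, and put $\hh=\max_{b\in A}\deg s_b$. By property (ii), each $b\in A$ shares its vertex with another flag $b'$ such that $b'\in A$ or $s_{b'}=1$. So Lemma \ref{vertex} applies to $b$ and $b'$, with both degrees at most $\hh$. Part (a) gives $\hh\ge\Lambda$.

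Let $\Sigma$ consist of $\Sigma_0$ and of the zeros and poles of all conjugates of the functions $s_b$, for $b\in A$. By Lemma \ref{vertex}(b) and (\ref{consts}),
\[ \chi=2g-2+|\Sigma|\ \le\ 2g+|\Sigma_0|+\frac{4n\hh}{\Lambda}\ \le\ \big(2g+|\Sigma_0|+4n\big)\frac{\hh}{\Lambda}\ \le\ \epsilon\hh. \]

Choose $b\in A$ with $\deg s_b=\hh$. By (\ref{mason}), the function $s_b-1$ has at least $(1-2\epsilon)\hh$ simple zeros outside $\Sigma$. On the other hand, $G$ has odd order. So by Corollary \ref{conj}, there are at most $4n^2\epsilon^{1/3}\hh$ points outside $\Sigma$ at which two distinct conjugates of the same function $s_a$, $a\in A$, both take the value $1$. By (\ref{consts}), we can therefore find a point $P\notin\Sigma$ such that
\begin{itemize}
\item $\ord_P(s_b-1)=1$;
\item for each $a\in A$, at most one of the distinct conjugates of $s_a$ takes the value $1$ at $P$.
\end{itemize}

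Let us compute $\partial_a(P)$ for a flag $a\in A$ with edge $p$. Let $G_a\subset G$ be the stabilizer of the function $s_a$, and put $t_a=\sum_{\kappa\in G_a}\kappa_p\in\bF_{p^3}$. This is the sum of the values of a character of $G_a$, so it equals $0$ or $|G_a|$. In particular, it lies in $\bF_p$. Grouping the terms of $\partial_a$ by cosets, we get
\[ \partial_a=t_a\sum_{\sigma}\ord\big(\sigma(s_a)-1\big)\,v_{(a,\sigma)}, \]
where $\sigma$ runs over representatives of $G/G_a$. By Lemma \ref{core}(i), we have $t_a\ne0$. None of the conjugates of $s_a$ has a pole at $P$, so at most one term of the sum is nonzero there. Hence $\partial_a(P)$ is an $\bF_p$-multiple of a single vector $v_{(a,\sigma)}$. For $a=b$, we get
\[ \partial_b(P)=t_bv_b\ne0. \]

Let $b'$ be the other flag on the edge of $b$. By Lemma \ref{core}(ii), either $b'\in A$ or $b'$ is trivial at this edge. In both cases $s_{b'}\ne1$, and $\partial_{b'}(P)$ is an $\bF_p$-multiple of some vector $v_{(b',\sigma)}$. By (\ref{indep}), it follows that $\partial_b(P)+\partial_{b'}(P)\ne0$. Since $P\notin\Sigma_0$, this contradicts Lemma \ref{edge}.
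\end{proof}

\begin{thebibliography}{GHMS}

\bibitem[Br]{Br} Brieskorn, E., \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. {\bf 2} (1966), 1--14.

\bibitem[CF]{CF} Conner, P. E., Floyd, E. E., \emph{On the construction of periodic maps without fixed points}, Proc. Amer. Math. Soc. {\bf 10} (1959), 354--360.

\bibitem[CZ]{CZ} Corvaja, P., Zannier, U., \emph{Some cases of Vojta's conjecture on integral points over function fields}, J. Algebraic Geom. {\bf 17} (2008), 295--333.

\bibitem[DP]{DP} tom Dieck, T., Petrie, T., \emph{Contractible affine surfaces of Kodaira dimension one}, Japan. J. Math. {\bf 16} (1990), 147--169.

\bibitem[El]{El} Elkik, R., \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 6} (1973), 553--603.

\bibitem[GHMS]{GHMS} Graber, T., Harris, J., Mazur, B., Starr, J., \emph{Rational connectivity and sections of families over curves}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 38} (2005), 671--692.

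\bibitem[GHS]{GHS} Graber, T., Harris, J., Starr, J., \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\bibitem[KZ]{KZ} Kaliman, S., Zaidenberg, M., \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups {\bf 4} (1999), 53--95.

\bibitem[KR]{KR} Koras, M., Russell, P., \emph{Contractible threefolds and $\bC^*$-actions on $\bC^3$}, J. Algebraic Geom. {\bf 6} (1997), 671--695.

\bibitem[La]{La} Lafon, G., \emph{Une surface d'Enriques sans point sur $\bC((t))$}, C. R. Math. Acad. Sci. Paris {\bf 338} (2004), 51--54.

\bibitem[Mi]{Mi} Milnor, J., \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies {\bf 61}, Princeton University Press, 1968.

\bibitem[Ni]{Ni} Nicaise, J., \emph{A trace formula for varieties over a discretely valued field}, J. Reine Angew. Math. {\bf 650} (2011), 193--238.

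\bibitem[No]{No} Nori, M. V., \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 16} (1983), 305--344.

\bibitem[Ol]{Ol} Oliver, R., \emph{Fixed-point sets of group actions on finite acyclic complexes}, Comment. Math. Helv. {\bf 50} (1975), 155--177.

\bibitem[OS]{OS} Ottem, J. C., Suzuki, F., \emph{An $\mathcal O$-acyclic variety of even index}, with an appendix by O. Wittenberg, Math. Ann. {\bf 388} (2024).

\bibitem[Ra]{Ra} Ramanujam, C. P., \emph{A topological characterisation of the affine plane as an algebraic variety}, Ann. of Math. (2) {\bf 94} (1971), 69--88.

\bibitem[Se]{Se} Serre, J.-P., \emph{Topics in Galois theory}, Jones and Bartlett, Boston, 1992.

\bibitem[Si]{Si} Singer, J., \emph{A theorem in finite projective geometry and some applications to number theory}, Trans. Amer. Math. Soc. {\bf 43} (1938), 377--385.

\bibitem[Ve]{Ve} Verdier, J.-L., \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. {\bf 36} (1976), 295--312.

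\bibitem[Za]{Za} Zaidenberg, M., \emph{Exotic algebraic structures on affine spaces}, St. Petersburg Math. J. {\bf 11} (2000), 703--760.

\end{thebibliography}

\end{document}
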